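# Hörmander's condition suffices for the noncommutative weak type (1,1) inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $L_2$-bounded singular integral whose kernel satisfies the classical Hörmander condition is of weak type $(1,1)$ on functions with values in a semifinite von Neumann algebra. This answers a question of Parcet, which had been settled for scalar convolution kernels. Our theorem allows non-convolution kernels with values in the relative commutant, holds on every doubling metric measure space, and needs no size condition. With a size condition, we also treat nondoubling measures of polynomial growth and maximal truncations.

## 1. Introduction

### Setting

Let $(\widetilde{\mathcal M},\tau)$ be a von Neumann algebra with a normal semifinite faithful trace. Let $\mathcal M$ be a von Neumann subalgebra on which $\tau$ is semifinite. Put
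$$\mathcal B=\mathcal M'\cap\widetilde{\mathcal M},\qquad \mathcal M_0=L_1(\mathcal M)\cap\mathcal M .$$
Let $(X,d)$ be a separable metric space with a Borel measure $\mu$ that is finite on bounded sets. The algebras $\mathcal N=L_\infty(\mu)\overline\otimes\mathcal M$ and $\widetilde{\mathcal N}=L_\infty(\mu)\overline\otimes\widetilde{\mathcal M}$ carry the trace $\operatorname{Tr}=\int d\mu\otimes\tau$. We write $\|\cdot\|$ for operator norms, and
$$\|h\|_{1,\infty}=\sup_{t>0}\ t\operatorname{Tr}\big(1_{(t,\infty)}(|h|)\big).$$

A *kernel* is a $\mathcal B$-valued function $k(x,y)$, defined for $x\ne y$, that is Bochner integrable on products of bounded sets at positive distance. A *singular integral with kernel $k$* is a bounded map $T:L_2(\mathcal N)\to L_2(\widetilde{\mathcal N})$ such that:

* $T(afb)=a(Tf)b$ for all $a,b\in\mathcal M$;
* $T(1_E\otimes a)(x)=\big(\int_Ek(x,y)\,d\mu(y)\big)a$ for bounded Borel $E$, $a\in\mathcal M_0$, and almost every $x\notin\overline E$.

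The first property is automatic for $T=T_0\otimes\mathrm{id}$ with $T_0$ scalar. It is also automatic for strong limits of integral operators with $\mathcal B$-valued kernels, the class to which the proof in [1] is reduced.

*Hörmander's condition* is
$$\int_{d(x,y)>2d(y,y')}\|k(x,y)-k(x,y')\|\,d\mu(x)\le H\qquad\text{for almost every }(y,y').\tag{H}$$

### Previous results

Parcet [14] proved the weak type $(1,1)$ inequality on $\mathbb R^n$ under a pointwise size condition and Hölder smoothness in both variables. He asked whether (H) suffices [14, Remark 5.5], and the question is repeated in [15, Remark 1.3]. The subsequent results are as follows.

* Cadilhac [1, Theorem 1.5] gave a shorter proof for $\mathcal B$-valued kernels with the same size and smoothness. He noted that (H) is not enough for that method.
* Cadilhac, Conde-Alonso and Parcet [2] replaced Hölder smoothness by an $L_2$ form of Hörmander's condition. They also treated measures of polynomial growth, again with more smoothness than (H).
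* Hong, Lai and Xu [7] treated maximal truncations under an $L_2$-integral condition. Lai and Xu [11] did so under a Dini-type $L_1$ condition with a supremum inside the integral. Both results assume a maximal strong type bound.
* Hong, Wang, Wang and Xu [9] proved that (H) suffices for **scalar convolution kernels on $\mathbb R^n$**. They also bounded the maximal truncations of such kernels, assuming a pointwise size condition and a maximal strong type bound. They state that they do not know how to extend their method to general kernels.

### New results

**Theorem A.** *Let $T$ be a singular integral whose kernel satisfies* (H), *and let $f\in L_1(\mathcal N)\cap L_2(\mathcal N)$.*

*(i) If $\mu$ is doubling, then*
$$\|Tf\|_{1,\infty}\le C(\|T\|+H)\|f\|_1,$$
*where $C$ depends only on the doubling constant.*

*(ii) Let $X=\operatorname{supp}\mu\subset\mathbb R^n$ and $0<s\le n$. If $\mu(B(x,r))\le r^s$ for all balls and $\|k(x,y)\|\le S|x-y|^{-s}$, then*
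$$\|Tf\|_{1,\infty}\le C_{n,s}(\|T\|+H+S)\|f\|_1 .$$

Part (i) answers Parcet's question for general kernels. It is new already for scalar kernels on $\mathbb R$ acting on matrix-valued functions. Compared with the main theorem of [1], it removes the size condition and all smoothness in $x$, and it weakens the smoothness in $y$ to (H).

**Theorem B.** *Let $T=T_0\otimes\mathrm{id}$ be a singular integral on $\mathbb R^n$, with Lebesgue measure and scalar kernel $k$. Suppose that both $k(x,y)$ and $k(y,x)$ satisfy* (H), *and that for almost every $x$*
$$\sup_{r>0}\int_{r\le|x-y|\le2r}\big(|k(x,y)|+|k(y,x)|\big)\,dy\le S .$$
*Put $T_\varepsilon f(x)=\int_{|x-y|>\varepsilon}k(x,y)f(y)\,dy$. For every $f\in L_1(\mathcal N)$ and $t>0$ there is a projection $e\in\mathcal N$ with*
$$\sup_{\varepsilon>0}\|e(T_\varepsilon f)e\|\le t,\qquad \operatorname{Tr}(1-e)\le C_n(\|T\|+H+S)\frac{\|f\|_1}{t}.$$

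This is the noncommutative form of a theorem of Grafakos [6]. It assumes no convolution structure, no pointwise size bound, and no maximal strong type bound.

Our theorems do not contain the result of [9] on general families of convolution operators under a joint Hörmander condition. Nor do they contain the recent results on rough homogeneous kernels, such as [3].

### Method

We use Cuculescu's projections [5] and the decomposition of [2]. The known obstacle is that the $L_1$ norms of the off-diagonal bad terms $p_jfq_j$ have no bounded sum.

We therefore fix the output point $x$ and estimate all generations together. Taking level sets reduces $k(x,\cdot)$ to an indicator function. After subtracting suitable running averages, we complete the off-diagonal sum to a positive operator $GfG$, whose norm is a trace. The remainder is controlled by a Cauchy–Schwarz argument in the spirit of [2] and the updating identity for a sample variance [16]. The result, Lemma 1, has an absolute constant and needs no regularity of the filtration.

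## 2. The key inequality

Let $(W,\mu)$ be a finite measure space with finite $\sigma$-algebras $\mathcal F_0\subset\dots\subset\mathcal F_N$ and conditional expectations $E_j$. In Sections 2 and 3 all functions are $\mathcal F_N$-measurable, so integrals over $W$ are finite sums.

Fix a positive function $f:W\to\mathcal M_0$, a number $\lambda>0$, and a constant projection $q_{-1}\in\mathcal M$. Put $f_j=E_jf$. Cuculescu's projections are
$$p_j=1_{(\lambda,\infty)}(q_{j-1}f_jq_{j-1}),\qquad q_j=q_{j-1}-p_j\qquad(0\le j\le N).$$
They are $\mathcal F_j$-measurable. Let $w_j=\tau(p_jfp_j)$, a nonnegative scalar function on $W$. By the spectral theorem,
$$q_jf_jq_j\le\lambda,\qquad p_jf_jq_j=0,\qquad \lambda\tau(p_j)\le E_jw_j .\tag{1}$$
Define
$$b=\sum_{j=0}^N(p_jfq_j+q_jfp_j)$$
and
$$\rho_j=w_j+E_jw_j+w_{j+1}+E_jw_{j+1}+E_{j+1}w_{j+1}\qquad(0\le j<N).$$
Since $\sum_jw_j\le\tau(f)$,
$$\sum_{j<N}\int\rho_j\le5\int\tau(f).\tag{2}$$

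**Lemma 1.** *Let $\phi$ be real-valued, and let $c_j$ be real-valued and $\mathcal F_j$-measurable for $0\le j<N$. Then*
$$\Big\|\int\phi\, b\Big\|_{L_1(\mathcal M)}\le60\sum_{j<N}\int|\phi-c_j|\,\rho_j .$$

**Proof.** If $N=0$, then $b=0$ by (1). Assume $N\ge1$.

By (1), $\int b=0$. Adding a common constant, we may therefore assume that $\phi$ and all $c_j$ are nonnegative. We then have
$$\phi=\int_0^\infty1_{\{\phi>\theta\}}\,d\theta,\qquad|\phi-c_j|=\int_0^\infty\big|1_{\{\phi>\theta\}}-1_{\{c_j>\theta\}}\big|\,d\theta .$$
So it suffices to treat the case where **$\phi$ and all $c_j$ take values in $\{0,1\}$**. In this case $|\phi-c_j|^2=|\phi-c_j|$.

Set $c_N=\phi$, $p_{N+1}=q_N$ and $w_{N+1}=\tau(q_Nfq_N)$. Fix $\epsilon>0$ and put
$$\Lambda=\sum_{j<N}\int|\phi-c_j|(\rho_j+\epsilon).$$

*Step 1: running averages.* For $0\le j\le N$ define the $\mathcal F_j$-measurable functions
$$a_j=\epsilon+E_jw_j+E_jw_{j+1},\qquad A_j=\sum_{l=0}^ja_l,\qquad z_j=\frac1{A_j}\sum_{l=0}^ja_lc_l\in[0,1].$$
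Put $z_{-1}=z_0=c_0$ and $\delta_j=|z_j-z_{j-1}|$, so that $\delta_0=0$. For $m\ge1$,
$$|c_m-z_{m-1}|=\frac{A_m}{a_m}\delta_m,\qquad|c_m-z_m|=\frac{A_{m-1}}{a_m}\delta_m .\tag{3}$$

Let $v_m=\sum_{l\le m}a_l(c_l-z_m)^2$. Then $v_0=0$ and
$$v_m-v_{m-1}=A_{m-1}\delta_m^2+a_m(c_m-z_m)^2=\frac{A_{m-1}A_m}{a_m}\delta_m^2 .$$
The weighted mean minimizes the weighted sum of squares. Hence, pointwise,
$$v_N\le\sum_{l\le N}a_l(c_l-\phi)^2=\sum_{l<N}a_l|\phi-c_l| .$$
Integrating gives
$$\sum_{m=0}^N\int a_m(c_m-z_m)^2\ \le\ \sum_{m=1}^N\int\frac{A_{m-1}A_m}{a_m}\delta_m^2\ \le\ \Lambda .\tag{4}$$

We also need
$$\sum_{j=1}^N\int\delta_j^2\,E_jw_j\le4\Lambda .\tag{5}$$
To prove it, note that (3) gives $\delta_j\le|c_j-c_{j-1}|+|c_{j-1}-z_{j-1}|$. Thus
$$\delta_j^2\le2|\phi-c_j|+2|\phi-c_{j-1}|+2(c_{j-1}-z_{j-1})^2 .$$
By the definition of $\rho_j$, the first two terms together contribute at most $2\Lambda$ to (5). The third term is $\mathcal F_{j-1}$-measurable, and $E_{j-1}w_j\le a_{j-1}$. So it contributes at most $2\Lambda$ by (4).

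*Step 2: completing the square.* Put $\sigma=2\phi-1\in\{\pm1\}$ and
$$\gamma_j=\sin\big(\tfrac\pi2|\phi-z_{j-1}|\big)\qquad(0\le j\le N+1).$$
Checking $\phi=0$ and $\phi=1$ separately gives
$$\phi-\sin^2\big(\tfrac\pi2z_{j-1}\big)=\sigma\gamma_j^2 .$$
The function $z_{j-1}$ is $\mathcal F_j$-measurable, and $E_j(p_jfq_j)=0$ by (1). Therefore
$$\int\phi\,b=\int\sigma\sum_{j=0}^N\gamma_j^2(p_jfq_j+q_jfp_j).\tag{6}$$

Define
$$G=\sum_{j=0}^{N+1}\gamma_jp_j,\qquad h_j=\sum_{m=j}^N(\gamma_m-\gamma_{m+1})q_m .$$
Since $q_m=\sum_{l=m+1}^{N+1}p_l$, we have $\gamma_jq_j=\sum_{l>j}\gamma_lp_l+h_j$. Consequently
$$\sum_{j=0}^N\gamma_j^2(p_jfq_j+q_jfp_j)=GfG-\sum_{j=0}^{N+1}\gamma_j^2p_jfp_j+\sum_{j=0}^N\gamma_j(p_jfh_j+h_jfp_j).\tag{7}$$
Both $GfG$ and $\sum_j\gamma_j^2p_jfp_j$ are positive and have trace $\sum_j\gamma_j^2w_j$. Put
$$U=\sum_{j=0}^{N+1}\int\gamma_j^2w_j,\qquad R=\sum_{j=0}^N\int\sigma\gamma_j\,p_jfh_j .$$
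Then (6) and (7) give
$$\Big\|\int\phi\,b\Big\|_1\le2U+2\|R\|_1 .\tag{8}$$

We have $\gamma_0^2\le\frac{\pi^2}4|\phi-c_0|$ and
$$\gamma_{j+1}^2\le\frac{\pi^2}2\big(|\phi-c_j|+(c_j-z_j)^2\big)\qquad(0\le j\le N).$$
The function $(c_j-z_j)^2$ is $\mathcal F_j$-measurable, and $E_jw_{j+1}\le a_j$. The definition of $\Lambda$ and (4) now yield
$$U\le\pi^2\Lambda .\tag{9}$$

*Step 3: the remainder.* Choose a contraction $u\in\mathcal M$ with $\|R\|_1=\tau(uR)$. Note that $u$ does not depend on the point of $W$. Pointwise,
$$|\tau(up_jfh_j)|=\big|\tau(p_jf^{1/2}\cdot f^{1/2}h_jup_j)\big|\le w_j^{1/2}\,\|f^{1/2}h_jup_j\|_2 .$$
By Cauchy–Schwarz,
$$\|R\|_1\le(UV)^{1/2},\qquad\text{where } V=\sum_{j=0}^N\int\|f^{1/2}h_jup_j\|_2^2 .\tag{10}$$

For $j\le m\le N$ introduce the positive $\mathcal F_m$-measurable weights
$$\kappa_{j,j}=1,\qquad\kappa_{j,m}=A_j^{1/2}\big(A_{m-1}^{-1/2}-A_m^{-1/2}\big)\quad(m>j).$$
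Telescoping gives $\sum_{m\ge j}\kappa_{j,m}\le2$. Also $|\gamma_m-\gamma_{m+1}|\le\frac\pi2\delta_m$. The triangle and Cauchy–Schwarz inequalities therefore give, pointwise,
$$\|f^{1/2}h_jup_j\|_2^2\le\frac{\pi^2}2\sum_{m=j}^N\frac{\delta_m^2}{\kappa_{j,m}}\,\tau(p_ju^*q_mfq_mup_j).$$
In the $m$-th term every factor except $f$ is $\mathcal F_m$-measurable. After integrating, we may replace $f$ by $f_m$. By (1),
$$\tau(p_ju^*q_mf_mq_mup_j)\le\lambda\tau(p_j)\le E_jw_j\le a_j .$$
Separating the terms with $m=j$, we obtain
$$V\le\frac{\pi^2}2\sum_{m=1}^N\int\delta_m^2\Big(E_mw_m+\sum_{j<m}\frac{a_j}{\kappa_{j,m}}\Big).$$
The elementary inequalities
$$A_{m-1}^{-1/2}-A_m^{-1/2}\ge\frac{a_m}{2A_mA_{m-1}^{1/2}},\qquad\sum_{j<m}a_jA_j^{-1/2}\le2A_{m-1}^{1/2}$$
show that $\sum_{j<m}a_j/\kappa_{j,m}\le4A_{m-1}A_m/a_m$. Hence (4) and (5) give $V\le4\pi^2\Lambda$.

Combining this with (8)–(10) gives $\|\int\phi\,b\|_1\le6\pi^2\Lambda\le60\Lambda$. Let $\epsilon\to0$. ∎

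## 3. Operator coefficients

For scalar kernels, Lemma 1 applied to real and imaginary parts is all we need. For $\mathcal B$-valued kernels we use the noncommutative Khintchine inequality of Lust-Piquard and Pisier [12]. It gives an absolute constant $K$ such that, for $y_\alpha\in L_1(\mathcal M)$ and independent standard real Gaussians $\eta_\alpha$,
$$\inf_{y_\alpha=u_\alpha+v_\alpha}\Big\{\Big\|\Big(\sum u_\alpha^*u_\alpha\Big)^{1/2}\Big\|_1+\Big\|\Big(\sum v_\alpha v_\alpha^*\Big)^{1/2}\Big\|_1\Big\}\le K\,\mathbb E\Big\|\sum\eta_\alpha y_\alpha\Big\|_1 .\tag{11}$$

**Lemma 2.** *In the setting of Section 2, let $\phi$ and $c_j$ be $\mathcal B$-valued, with $c_j$ being $\mathcal F_j$-measurable. Then*
$$\Big\|\int\phi\,b\Big\|_{L_1(\widetilde{\mathcal M})}\le120K\sum_{j<N}\int\|\phi-c_j\|\,\rho_j .$$

**Proof.** It suffices to treat self-adjoint $\phi$ and $c_j$, with constant $60K$. Let $k_1,\dots,k_r$ be the distinct values taken by these functions.

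Let $\mathcal E:\widetilde{\mathcal M}\to\mathcal M$ be the trace-preserving conditional expectation, and put $\Gamma_{\alpha\beta}=\mathcal E(k_\alpha k_\beta)$. The matrix $\Gamma$ is positive. Its entries lie in the centre of $\mathcal M$, because $k_\alpha k_\beta$ commutes with $\mathcal M$. For $x\in L_1(\mathcal M)$,
$$\tau(k_\alpha k_\beta x)=\tau(k_\beta xk_\alpha)=\tau(k_\beta k_\alpha x),$$
so $\Gamma_{\alpha\beta}=\Gamma_{\beta\alpha}=\Gamma_{\alpha\beta}^*$.

Fix $\epsilon>0$. By the spectral theorem there are finitely many nonzero central projections $e\in\mathcal M$ with sum $1$, and real positive definite matrices $\Gamma^e$, such that
$$(\Gamma+\epsilon I)e\le\Gamma^ee\le(\Gamma+3\epsilon I)e .$$
Fix one such $e$. Let $P=(\Gamma^e)^{1/2}$, and let $\xi=P\eta$ be the Gaussian vector with covariance $\Gamma^e$. Then
$$\mathbb E|\xi_\alpha-\xi_\beta|\le\big(\|k_\alpha-k_\beta\|^2+6\epsilon\big)^{1/2}.\tag{12}$$

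We claim that for $x_\alpha\in eL_1(\mathcal M)$,
$$\Big\|\sum k_\alpha x_\alpha\Big\|_1\le K\,\mathbb E\Big\|\sum\xi_\alpha x_\alpha\Big\|_1 .\tag{13}$$
Put $\tilde k_\alpha=\sum_\beta(P^{-1})_{\alpha\beta}\,ek_\beta$. These operators are self-adjoint, commute with $\mathcal M$, and satisfy $(\mathcal E(\tilde k_\alpha\tilde k_\beta))_{\alpha,\beta}\le I$. For $y_\alpha\in\mathcal M_0$ and $Y=\sum\tilde k_\alpha y_\alpha$, Kadison's inequality gives
$$\mathcal E(|Y|)^2\le\mathcal E(Y^*Y)\le\sum y_\alpha^*y_\alpha .$$
Taking square roots and traces, $\|Y\|_1\le\|(\sum y_\alpha^*y_\alpha)^{1/2}\|_1$. The same argument for $Y^*$ gives $\|Y\|_1\le\|(\sum y_\alpha y_\alpha^*)^{1/2}\|_1$.

Both bounds extend to $y_\alpha\in L_1(\mathcal M)$ by density. By (11), $\|Y\|_1\le K\,\mathbb E\|\sum\eta_\alpha y_\alpha\|_1$. Choosing $y=Px$ proves (13).

Now apply (13) to $x_\alpha=\int_{\{\phi=k_\alpha\}}eb$. Let $\phi^\xi$ and $c_j^\xi$ be the real functions obtained by replacing each value $k_\alpha$ by $\xi_\alpha$. Then $\sum\xi_\alpha x_\alpha=\int\phi^\xi eb$.

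The data $(ef,eq_{-1})$ have Cuculescu projections $ep_j$ and $eq_j$. Their weights $\rho_j^e$ satisfy $\sum_e\rho_j^e=\rho_j$. Applying Lemma 1 for each value of $\xi$, and then (12), gives
$$\Big\|\int\phi\,eb\Big\|_1\le60K\sum_{j<N}\int\big(\|\phi-c_j\|^2+6\epsilon\big)^{1/2}\rho_j^e .$$
Sum over $e$ and let $\epsilon\to0$. ∎

## 4. The bad function

Let $X_0\subset X$ be a bounded Borel set. A *cube system* on $X_0$ is a sequence $\mathcal D_0=\{X_0\},\mathcal D_1,\dots$ with the following properties.

* Each $\mathcal D_j$ is a countable partition of $X_0$, up to a null set, into Borel sets of positive measure.
* Each $Q\in\mathcal D_j$ with $j\ge1$ is contained in a parent $\widehat Q\in\mathcal D_{j-1}$.
* The cubes generate the Borel $\sigma$-algebra of $X_0$ up to null sets.

A cube is always considered together with its generation $j$. Put
$$Q^*=\{x\in X:d(x,Q)\le2\operatorname{diam}Q\}.$$
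Then $Q^*\subset(\widehat Q)^*$. We assume that for some $D$ and all cubes $Q$,
$$\mu(Q^*)\le D\mu(Q).\tag{14}$$

Call $f$ *simple* if it is a finite sum of functions $1_R\otimes a_R$, with $a_R\in\mathcal M_0$ and all $R$ in one generation $\mathcal D_N$. By martingale convergence, simple functions are dense in $L_1\cap L_2$ over $X_0$.

Fix a nonzero simple $f\ge0$ and $\lambda>0$. Call a cube of generation at most $N$ *active* if the average $f_Q$ of $f$ over it is nonzero. There are finitely many active cubes. Let $\mathcal F_j$ be the finite $\sigma$-algebra on $X_0$ generated by the active cubes of generation at most $j$. Each active cube of generation $j$ is an atom of $\mathcal F_j$, and $f$ vanishes on all other atoms.

Construct $p_j,q_j,w_j,\rho_j$ as in Section 2, with $q_{-1}=1$. For an active $Q\in\mathcal D_j$, let $p_Q$ and $q_Q$ be the values of $p_j$ and $q_j$ on $Q$. The function $p_j$ vanishes off these cubes. All sums over cubes below run over active cubes.

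The decomposition of [2] is $f=g+\sum_QF_Q$, where
$$g=q_Nfq_N+\sum_{j=0}^Np_jf_jp_j,\qquad F_Q=1_Q\big(p_Q(f-f_Q)p_Q+p_Qfq_Q+q_Qfp_Q\big).$$
As in [14, 1], put $\zeta(x)=1-\bigvee_{Q:\,x\in Q^*}p_Q$. By (1) and (14),
$$\operatorname{Tr}(1-\zeta)\le\sum_Q\mu(Q^*)\tau(p_Q)\le\frac D\lambda\|f\|_1 .\tag{15}$$

For $x\in X$, let $\mathcal W(x)$ be the set of active cubes $W$ such that $x\notin W^*$ and either $W$ is the root or $x\in(\widehat W)^*$. These cubes are disjoint. Their active descendants, themselves included, are exactly the active cubes $Q$ with $x\notin Q^*$.

Let $F^W$ be the sum of $F_Q$ over $W$ and its descendants. For a kernel $k$, put
$$Y^k_W(x)=\int_Wk(x,y)F^W(y)\,d\mu(y).$$

**Proposition 3.** *There is an absolute constant $C$ such that every kernel satisfying* (H) *obeys*
$$\int_X\sum_{W\in\mathcal W(x)}\|Y^k_W(x)\|_1\,d\mu(x)\le CH\|f\|_1 .$$

**Proof.** Let $k_Q(x)=\mu(Q)^{-1}\int_Qk(x,y)\,d\mu(y)$, which is defined for almost every $x\notin Q^*$. Averaging (H) shows that for almost every $y\in Q$ and every cube $R\subset Q$,
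$$\int_{X\setminus Q^*}\|k(x,y)-k_Q(x)\|\,d\mu(x)\le H,\qquad\int_{X\setminus Q^*}\|k_R-k_Q\|\,d\mu\le H.\tag{16}$$

The diagonal terms are treated classically. We have
$$\int_Qk(x,y)\,p_Q(f(y)-f_Q)p_Q\,d\mu(y)=\int_Q\big(k(x,y)-k_Q(x)\big)p_Qf(y)p_Q\,d\mu(y).$$
By (16), their total contribution is at most $H\sum_j\int w_j\le H\|f\|_1$.

Now fix $x$ and a cube $W\in\mathcal W(x)$ of generation $i$. The off-diagonal part of $F^W$ is
$$b^W=1_W\sum_{j=i}^N(p_jfq_j+q_jfp_j).$$
Let $R_j(y)$ be the active cube containing $y$ whose generation is largest subject to being at most $j$. On $W$ define
$$c_j(y)=k_{R_j(y)}(x)\quad(i\le j\le N),\qquad\phi=c_N .$$
Each $c_j$ is $\mathcal F_j$-measurable. The function $b^W$ is constant on each active cube of generation $N$ and vanishes elsewhere. Hence
$$\int_W k(x,y)b^W(y)\,d\mu(y)=\int_W\phi\,b^W .$$

Apply Lemma 2 on $W$, with the filtration $\mathcal F_i,\dots,\mathcal F_N$ and the initial projection $q_{i-1}$, which is constant on $W$. The weight $\rho_j$ vanishes off the active cubes $Q\in\mathcal D_j$, and $c_j=k_Q(x)$ on such a cube. Summing over $W\in\mathcal W(x)$ bounds the off-diagonal contribution at $x$ by
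$$120K\sum_{j<N}\ \sum_{Q\in\mathcal D_j:\ x\notin Q^*}\ \int_Q\|k_{R_N(y)}(x)-k_Q(x)\|\,\rho_j(y)\,d\mu(y).$$
Integrate in $x$. By Tonelli's theorem, (16) and (2), the result is at most $600KH\|f\|_1$. ∎

Suppose now that $k$ is the kernel of a singular integral $T$. Each term of $F_Q$ has $p_Q$ as a left or right factor. By the bimodule property, $\zeta(TF_Q)\zeta=0$ on $Q^*$. Thus
$$\zeta(x)\,T(f-g)(x)\,\zeta(x)=\zeta(x)\sum_{W\in\mathcal W(x)}Y^k_W(x)\,\zeta(x),$$
and Proposition 3 gives
$$\|\zeta\,T(f-g)\,\zeta\|_1\le CH\|f\|_1 .\tag{17}$$
For the same reason,
$$\zeta\,T(p_0f_0p_0)\,\zeta=0\quad\text{on }X_0.\tag{18}$$

## 5. Proof of Theorem A

Put $L=\|T\|+H$ in case (i) and $L=\|T\|+H+S$ in case (ii). We may assume $L>0$. In this section, $C$ depends only on the doubling constant in case (i), and only on $n$ and $s$ in case (ii).

In each case we will find cube systems satisfying (14) with a uniform $D$, whose roots $X_0$ exhaust $X$. For simple $f\ge0$ and $\lambda>0$, we will then find $g'$ such that
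$$\|g'\|_2^2\le C\lambda\|f\|_1,\qquad\|1_{X_0}\zeta\,T(f-g')\,\zeta\|_1\le CL\|f\|_1 .\tag{19}$$

This suffices. Indeed, write
$$Tf=Tg'+\zeta T(f-g')\zeta+(1-\zeta)T(f-g')+\zeta T(f-g')(1-\zeta).$$
Each of the last two terms has support of trace at most $\operatorname{Tr}(1-\zeta)$. Chebyshev's inequality, (15) and (19) give
$$\operatorname{Tr}\big(1_{(t,\infty)}(|1_{X_0}Tf|)\big)\le C\Big(\frac{L^2\lambda}{t^2}+\frac Lt+\frac1\lambda\Big)\|f\|_1 .$$
Taking $\lambda=t/L$ yields $\|1_{X_0}Tf\|_{1,\infty}\le CL\|f\|_1$.

A general simple function is a combination of four positive ones. Weak $L_1$ bounds pass to limits in $L_2$. By density,
$$\|1_{X_0}T(1_{X_0}f)\|_{1,\infty}\le CL\|f\|_1\qquad(f\in L_1\cap L_2).$$
As $X_0$ exhausts $X$, the function on the left converges to $Tf$ in $L_2$, and the theorem follows.

### (i) Doubling measures

By [10, Theorem 2.2], there are absolute constants $0<\delta<1$ and $c_1,c_2>0$, and nested countable Borel partitions $\mathcal Q_l$ of $X$, $l\in\mathbb Z$, with the following property. Each $Q\in\mathcal Q_l$ has a point $x_Q$ such that
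$$B(x_Q,c_1\delta^l)\subset Q\subset B(x_Q,c_2\delta^l).$$

Fix $x_0\in X$. Let $X_0$ be the union of the cubes of $\mathcal Q_l$ that meet $B(x_0,\delta^l)$. For $j\ge1$, let $\mathcal D_j$ consist of the cubes of $\mathcal Q_{l+j-1}$ contained in $X_0$. This is a cube system, and its root exhausts $X$ as $l\to-\infty$. Doubling gives both (14) and $\mu(\widehat Q)\le D\mu(Q)$, with $D$ depending only on the doubling constant.

For $j\ge1$ it follows that
$$p_jf_jp_j\le Dp_jf_{j-1}p_j\le D\lambda p_j .$$
Hence $g'=g-p_0f_0p_0$ satisfies $0\le g'\le D\lambda$ and $\|g'\|_1\le\|f\|_1$. Together with (17) and (18), this proves (19).

### (ii) Polynomial growth

We use the following result of Conde-Alonso and Parcet, based on the David–Mattila lattice. It is [4, Theorem A and its proof], with the parameters $\alpha=2\cdot28^2$ and $\beta=\alpha^{n+1}$ chosen in Section 2 there.

> There is a two-sided atomic filtration of $\operatorname{supp}\mu$, generating the Borel sets up to null sets, in which the ancestors of an atom exhaust $\operatorname{supp}\mu$. Each atom $Q$ has a ball $B_Q$ such that $B_Q\cap\operatorname{supp}\mu\subset Q\subset28B_Q$ and $\mu(\alpha B_Q)\le\beta\mu(B_Q)$. Moreover, for $y\in Q$,
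> $$\int_{\alpha B_{\widehat Q}\setminus56B_Q}|x-y|^{-s}\,d\mu(x)\le C_{n,s}.$$

Take as roots the ancestors of a fixed atom. Since $Q^*\subset\alpha B_Q$, condition (14) holds with $D=\beta$. For $y\in Q$ we also have
$$\int_{56B_Q\setminus Q^*}|x-y|^{-s}\,d\mu(x)\le\frac{\beta\mu(Q)}{(2\operatorname{diam}Q)^s}\le\beta .$$
The size condition therefore gives
$$\int_{(\widehat Q)^*\setminus Q^*}\|k_Q\|\,d\mu\le CS.\tag{20}$$

We use the Gundy-type good function of [2]. Put
$$g_j=E_{j-1}(p_jf_jp_j)\quad(1\le j\le N),\qquad g_{N+1}=q_Nfq_N,\qquad g'=\sum_{j=1}^{N+1}g_j .$$
By (1), $g_j=q_{j-1}f_{j-1}q_{j-1}-E_{j-1}(q_jf_jq_j)$ for $j\le N$. Telescoping gives
$$E_{j-1}\sum_{l\ge j}g_l=q_{j-1}f_{j-1}q_{j-1}\le\lambda .$$
Each $g_j$ is positive and $\mathcal F_{j-1}$-measurable, so
$$\|g'\|_2^2\le2\sum_j\operatorname{Tr}\Big(g_j\sum_{l\ge j}g_l\Big)\le2\lambda\|f\|_1 .$$

Let $m_Q=\mu(Q)p_Qf_Qp_Q$. Then $\sum_Q\tau(m_Q)\le\|f\|_1$ and
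$$g-g'=p_0f_0p_0+\sum_{j=1}^N\sum_{Q\in\mathcal D_j}\Big(\frac{1_Q}{\mu(Q)}-\frac{1_{\widehat Q}}{\mu(\widehat Q)}\Big)m_Q .$$
Apply $\zeta T(\cdot)\zeta$ to the summand indexed by $Q$, and estimate its $L_1$ norm in three parts.

* Outside $(\widehat Q)^*$ it equals $\zeta(k_Q-k_{\widehat Q})m_Q\zeta$. By (16), this contributes at most $H\tau(m_Q)$.
* Inside $(\widehat Q)^*$, the term coming from $1_Q$ vanishes on $Q^*$. By (20), it contributes at most $CS\tau(m_Q)$.
* For the term coming from $1_{\widehat Q}$, write $T(1_{\widehat Q}m_Q)=T(1_{\widehat Q}m_Q^{1/2})\,m_Q^{1/2}$. By Hölder's inequality and (14), it contributes at most $\sqrt D\,\|T\|\,\tau(m_Q)$ inside $(\widehat Q)^*$.

Summing over $Q$ and using (17) and (18) proves (19). ∎

## 6. Proof of Theorem B

Normalize so that $\|T\|+H+S=1$. First let $f\ge0$ be a finite sum of indicators of dyadic cubes with coefficients in $\mathcal M_0$, and fix $\lambda>0$.

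Use Section 4 with the dyadic subdivisions of $X_0=[-2^l,2^l)^n$. For large $l$, the function $f$ is supported in $X_0$ and $f_0\le\lambda$, so $p_0=0$. As in Section 5(i),
$$0\le g\le2^n\lambda,\qquad\|g\|_2^2\le2^n\lambda\|f\|_1 .$$

*The good part.* Let $M_r$ denote averaging over balls of radius $r$. We use the Cotlar-type argument of [6]. For $B=B(x,\varepsilon/2)$ and almost every $x$,
$$M_{\varepsilon/2}(Tg)(x)-T_\varepsilon g(x)=\frac1{|B|}\int_{2B}\overline{T_0^*1_B}\;g+\frac1{|B|}\int_B\int_{|x-y|>\varepsilon}\big(k(x',y)-k(x,y)\big)g(y)\,dy\,dx' .$$
By Cauchy–Schwarz, the first term has operator norm at most $2^{n/2}\|T\|\,\|g\|$. By (H) for the transposed kernel, the second has norm at most $H\|g\|$.

Mei's maximal inequality ([13]; see also [8]) states the following. For positive $h\in L_1(\mathcal N)$ and $\theta>0$, there is a projection $e_1$ with $\operatorname{Tr}(1-e_1)\le C_n\|h\|_1/\theta$ and $e_1(M_rh)e_1\le\theta$ for all $r>0$.

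Take $h=|Tg|^2$ and $\theta=\lambda^2$. Since $|M_r(Tg)|^2\le M_r(|Tg|^2)$, we get $\|M_r(Tg)e_1\|\le\lambda$. Thus
$$\sup_\varepsilon\|e_1(T_\varepsilon g)e_1\|\le C_n\lambda,\qquad\operatorname{Tr}(1-e_1)\le C_n\|f\|_1/\lambda .\tag{21}$$

*The bad part.* Let $k'$ be $\operatorname{Re}k$ or $\operatorname{Im}k$, and let $T'_\varepsilon$ be its truncation. Both $k'$ and $|k'|$ satisfy (H). Define
$$Z(x)=\sum_{k'}\ \sum_{W\in\mathcal W(x)}\Big(\big|Y_W^{k'}(x)\big|+\big|Y_W^{|k'|}(x)\big|\Big).$$
By Proposition 3, $\|Z\|_1\le C\|f\|_1$.

Since $\zeta(x)F_Q(y)\zeta(x)=0$ for $x\in Q^*$, we have
$$\zeta(x)\,T'_\varepsilon(f-g)(x)\,\zeta(x)=\zeta(x)\sum_{W\in\mathcal W(x)}I_W\,\zeta(x),$$
where
$$I_W=\int_W1_{\{|x-y|>\varepsilon\}}\,k'(x,y)F^W(y)\,dy .$$
Each $I_W$ is self-adjoint. If the indicator is constant on $W$, then $\pm I_W\le|Y_W^{k'}(x)|$.

Otherwise, $x\notin W^*$ forces $W\subset\{y:\varepsilon/2<|x-y|<2\varepsilon\}$. If $W$ has generation $i$, then
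$$F^W=1_Wq_{i-1}(f-g)q_{i-1}\ge-2^n\lambda .$$
Hence
$$\pm I_W\le\int_W|k'|\,(F^W+2^n\lambda)+2^n\lambda\int_W|k'|=Y_W^{|k'|}(x)+2^{n+1}\lambda\int_W|k'(x,y)|\,dy .$$
These cubes are disjoint and lie in the same annulus, so the last integrals sum to at most $2S\le2$. For every $\varepsilon$ we conclude that
$$\pm\,\zeta\,T'_\varepsilon(f-g)\,\zeta\le\zeta Z\zeta+2^{n+2}\lambda .$$

Put $e=e_1\wedge\zeta\wedge1_{[0,\lambda]}(Z)$. By (15), (21) and Chebyshev's inequality,
$$\sup_\varepsilon\|e(T_\varepsilon f)e\|\le C_n\lambda,\qquad\operatorname{Tr}(1-e)\le C_n\|f\|_1/\lambda .$$
Choose $\lambda=t/C_n$. Splitting into four positive parts and intersecting the projections proves the theorem for all dyadic simple functions.

*General $f$.* The size condition in $x$ shows that each $T_\varepsilon$ is continuous from $L_1(\mathcal N)$ to $L_{1,\mathrm{loc}}(\mathbb R^n;L_1(\mathcal M))$. Write $f=\sum_{\nu\ge1}f^\nu$, with $f^\nu$ dyadic simple and $\|f^\nu\|_1\le8\cdot4^{-\nu}\|f\|_1$. Let $e^\nu$ be the projection obtained for $f^\nu$ at height $2^{-\nu}t$. Then $e=\bigwedge_\nu e^\nu$ has the required properties. ∎
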